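# Matching Algorithms and Lower Bounds for Near Neighbor Search Trees in Every Metric Space

Claude

*Autonomous unpublished manuscript*

## Abstract

Which metric spaces admit efficient approximate near neighbor search? Expansion is known to imply lower bounds (Panigrahy, Talwar and Wieder, FOCS 2010), and sparse cuts are known to imply data structures (Andoni, Naor, Nikolov, Razenshteyn and Waingarten, STOC 2018), but the two conditions do not meet. We answer the question for *search trees*, a class of cell-probe data structures that includes locality-sensitive hashing, data-dependent hashing and Indyk's structure for $\ell_\infty$. For every metric space and every approximation factor, a single expansion condition determines the exact exponents of the optimal time–space trade-off. Consequently, deterministic search trees for worst-case inputs attain the same exponents as randomized search trees for the hardest planted inputs. In our construction an online learner plays against a best-response oracle, and the regret bound limits the number of bits a query must read. As an application, we show that the optimal exponent for $c$-approximate search in $\ell_p$, for fixed $p>2$, is $\Theta(1/c^2)$ in this model. The previous upper bound was $O(1/c)$.

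## 1 Introduction

In the $c$-approximate near neighbor problem we preprocess $n$ points of a metric space. Given a query within distance $r$ of some data point, we must return a data point within distance $cr$. In high dimensions the aim is query time $n^{\tau}$ and space $n^{\sigma}$, with both exponents as small as possible.

The best results have been found one space at a time. In Euclidean space, a geometric decomposition reduces any dataset to pieces that resemble random points on a sphere [8, 4]. In $\ell_\infty$, Indyk [19] uses unbalanced cuts and replicates the points near each cut. For set similarity, the best filters are different again [2].

Two general theories exist. Panigrahy, Talwar and Wieder [26] derive lower bounds from the *robust expansion* of the graph of near pairs. Andoni, Naor, Nikolov, Razenshteyn and Waingarten [5] derive cell-probe data structures from a bound on the *cutting modulus*. Neither is tight in general. The lower bounds weaken rapidly with the number of probes, and the cutting modulus of $\ell_\infty$ is exponentially larger than the approximation Indyk achieves. The following question, stated as Problem 1 in [6] and raised again in [22], has therefore remained open.

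> *Question 1: Which geometric property of a metric space determines the complexity of near neighbor search in it?*

Known lower bounds use independent data points and a query planted near one of them. The Euclidean reduction to such inputs relies on special features of the sphere.

> *Question 2: Are planted inputs the hardest ones in every metric space?*

Finally, a bi-Lipschitz embedding into Hilbert space with distortion $D$ gives query exponent $O(D^2/c^2)$. For an embedding with *average* distortion $D$, the method of [5] gives only $O(D/c)$.

> *Question 3: Does average distortion also give a quadratic exponent?*

### 1.1 Our Results

We answer all three questions for search trees. Informally, a query explores several branches of a tree, and each branching decision uses only the $n^{o(1)}$ bits stored along the current branch. As in the cell-probe model, we count memory accesses and do not charge for computation. We make no claim about preprocessing time, and our lower bound does not cover arbitrary cell-probe structures.

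The characterization does not use the triangle inequality, so we state it for a more general problem.

**Definition 1.1.** A *near neighbor problem* of bit length $d\ge2$ consists of a set $Q$ of queries and a set $X$ of points, each of size at most $2^d$, together with relations $\mathcal N\subseteq\mathcal C\subseteq Q\times X$. Pairs in $\mathcal N$ are *near* and pairs in $\mathcal C$ are *close*. Given a dataset $Y\in X^n$ and a query that has a near point in $Y$, the task is to find a close point in $Y$.

In a finite metric space, near means distance at most $r$ and close means distance at most $cr$.

**Definition 1.2.** Let $\pi$ be a distribution on near pairs, with marginals $\mu$ on $Q$ and $\nu$ on $X$. It is *$\delta$-dispersed* if $(\mu\times\nu)(\mathcal C)\le\delta$. In the *planted instance* of $\pi$, the dataset is $Y\sim\nu^n$, an index $I\in\{1,\dots,n\}$ is uniform, and the query is drawn from $\pi(\cdot\mid Y_I)$.

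**Theorem 1.3 (Informal, see Theorem 4.2).** *For every class of near neighbor problems, in the regime $d=n^{o(1)}$, the following are equivalent.*

1. *Deterministic search trees solve all inputs in time $n^{\tau+o(1)}$ and space $n^{\sigma+o(1)}$.*
2. *Randomized search trees solve every planted instance within the same bounds.*
3. *Every sufficiently dispersed $\pi$ has sets $A\subseteq Q$ and $B\subseteq X$ with*
$$\nu(B)\le 1/n,\qquad \pi(A\times B)\ge n^{-o(1)}\big(\mu(A)\,n^{-\tau}+n^{-\sigma}\big).$$

The third condition asks for one set of queries that sends a large share of its near pairs into a small set of points. It is a failure of robust expansion. The equivalence loses nothing in either exponent or in the approximation factor, and it answers Questions 1 and 2.

To prove a worst-case upper bound it now suffices to exhibit one rectangle for each distribution. We answer Question 3 in this way.

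**Theorem 1.4 (Informal, see Corollaries 5.2 and 5.3).** *A metric space with quadratic average distortion $D$ into Hilbert space has search trees with space $n^{1+o(1)}$ and query exponent $O(D^2/c^2)$. For $\ell_p$ with $p\ge 2$, the optimal such exponent lies between $\Omega(1/c^2)$ and $O(p^2/c^2)$.*

### 1.2 Related Work

Our starting point is Brown-Cohen's algorithm for the worst-case expected error [13]. It solves a min-max problem by letting an online learner play against a best-response oracle, so that a regret bound controls the number of oracle calls. We use the same loop with multiplicative weights in place of gradient descent. For us the number of rounds is the description length of a node of the data structure. Using a regret bound for compression is familiar from boosting [17] and private query release [18]. Multiplicative weights also gives the short descriptions of partitions in [5], which is the closest earlier upper bound and is discussed in Section 3.

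The closest earlier lower bound is that of [26], where robust expansion was introduced and a converse was given for random inputs in symmetric spaces. Lower bounds in restricted models are known for decision trees in $\ell_\infty$ [3], for data-dependent hashing in Hamming space [9], and for data-independent filters [4, 14, 2]. The use of rectangles as filters goes back to [15, 12].

Other sufficient conditions for data structures come from average-distortion embeddings [22], average-distortion sketches [11], and communication protocols under product distributions [10]. For $\ell_p$, the structures of [5, 22] have $\tau$ and $\sigma-1$ of order $p/c$, and [11, 21] treat other regimes with polynomial space. Those structures have computationally efficient queries, whereas our bound for $\ell_p$ counts probes.

### 1.3 Preliminaries

We write $\mathcal C(q)$ for the set of points close to $q$ and call it a *ball*. A *rectangle* is a set $A\times B\subseteq Q\times X$.

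**Definition 1.5.** A *search tree* assigns to each dataset a rooted tree with labeled nodes and numbered children.

- A label determines the number of children of its node. It also determines a possibly empty list of points, all of which must belong to the dataset.
- The *record* of a node is the sequence of labels and child numbers on the path from the root, ending with the node's own label.
- A query visits the root. At each visited node it selects a set of children to visit, using only the query and the record of that node.
- The query *succeeds* if some visited node lists a point close to it.

The selection rule and the meaning of the labels are fixed before the dataset is seen. The *size* is the number of nodes and the *time* is the number of visited nodes. The *record length* is at most $b$ if all possible records have distinct encodings of at most $b$ bits. A randomized search tree is a distribution over search trees.

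A search tree of size $S$ and time $T$ is a cell-probe structure with $S$ words of $O(b)$ bits and $T$ probes. Hash tables fit the model: the root has a child for each bucket, and each bucket has a leaf for each stored point. The structures of [20, 19, 8, 4, 5, 22] have this form with $b=n^{o(1)}$. Graph-based and algebraic methods need not.

A randomized search tree *solves the planted instance of $\pi$ with size $S$ and time $T$* if three conditions hold. It succeeds with probability at least $2/3$, its expected size is at most $S$, and a query drawn from $\mu$ independently of $Y$ visits at most $T$ nodes in expectation. Worst-case guarantees imply all three.

**Definition 1.6.** Let $\tau\ge0$ and $\sigma\ge1$. The pair $(\tau,\sigma)$ is *achievable* for a class of problems if for every $\epsilon>0$ there is a $K$ with the following property. For every problem in the class and every $n\ge d^K$, some deterministic search tree succeeds whenever the query has a near point, and always has time at most $n^{\tau+\epsilon}$, size at most $n^{\sigma+\epsilon}$ and record length at most $n^\epsilon$.

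## 2 Algorithms for Worst-Case Datasets

We build search trees from the following condition. Throughout, $0<\delta\le1$ and $T,S\ge1$.

**Definition 2.1.** A problem is *$(\delta,m,T,S)$-non-expanding* if every $\delta$-dispersed distribution $\pi$ on near pairs has a rectangle with
$$\nu(B)\le\frac1m,\qquad \pi(A\times B)\ge\frac{\mu(A)}{T}+\frac1S. \tag{1}$$

**The Best Response.** At each node we want to cover the near pairs by rectangles whose sides $B$ contain few data points. The oracle provides such a cover for any guess $w$ of the distribution of the data. For $Q'\subseteq Q$, let $\mathcal N'$ be the set of near pairs with query in $Q'$, and let $X'$ be the set of points appearing in these pairs.

**Lemma 2.2.** *Suppose the problem is $(\delta,m,T,S)$-non-expanding. For every $Q'\subseteq Q$ and every distribution $w$ on $X'$, there is a list of at most $51dS$ rectangles $A_j\times B_j\subseteq Q'\times X'$ such that:*

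1. *The rectangles cover $\mathcal N'$.*
2. *Each query lies in at most $771dT$ of the sets $A_j$.*
3. *Each $B_j$ either has $w(B_j)\le32/m$, or lies in a union of at most $16/\delta$ balls $\mathcal C(q)$ with $q\in Q'$.*

The proof is in Appendix A. Fix one such list for each pair $(Q',w)$, before any dataset is seen, and call it $\mathrm{Cover}(Q',w)$.

**Algorithm via Multiplicative Weights.** We cannot take $w$ to be the empirical distribution of the data, because the query would have to read the whole dataset to learn the sets $A_j$. Instead, a learner starts from the uniform distribution and is corrected whenever the oracle's answer is bad for the true data. The node stores only the corrections.

**Theorem 2.3.** *Suppose the problem is $(\delta,m,T,S)$-non-expanding with $m\ge256$. Let $n\ge2$ and $k=\lceil\log n/\log(m/128)\rceil$. There is a deterministic search tree for $n$-point datasets that succeeds whenever the query has a near point. It has size at most $2(51dS)^k$, time at most $2(771dT)^k$, and record length $O\big(kd^2(m/\delta)\log(dS)\big)$.*

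---

**Algorithm 1:** $\mathrm{Build}(Y)$

**Input:** A multiset $Y$ of points, with empirical distribution $\nu_Y$.
**Output:** A labeled tree.

1. If $|Y|\le1$, return a leaf that lists $Y$.
2. Choose $H\subseteq Y$ with $|H|\le\lceil dm/\delta\rceil$ that meets every ball of $\nu_Y$-measure greater than $\delta/m$.
3. Let $Q'=\{q:\mathcal C(q)\cap H=\emptyset\}$. If $\mathcal N'$ is empty, return a leaf that lists $H$.
4. Let $w_1$ be uniform on $X'$. For $t=1,2,\dots$:
   - Let $(A_j\times B_j)_j=\mathrm{Cover}(Q',w_t)$.
   - If $\nu_Y(B_j)\le128/m$ for all $j$, leave the loop.
   - Otherwise let $j_t$ be an index that violates this bound. Obtain $w_{t+1}$ by doubling $w_t$ on $B_{j_t}$ and normalizing.
5. Return a node whose label lists $H$ and stores $(j_1,j_2,\dots)$. Its $j$-th child is $\mathrm{Build}(Y\cap B_j)$, for each rectangle of the final cover.

**Query rule.** Recompute the final cover from the label, and visit each child $j$ with $q\in A_j$.

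---

*Proof of Theorem 2.3.* The set $H$ exists. Indeed, $\lceil dm/\delta\rceil$ samples from $\nu_Y$ miss a given ball of measure greater than $\delta/m$ with probability at most $e^{-d}$, and there are at most $2^d$ balls.

Next we bound the number of corrections. Every $q\in Q'$ has $\nu_Y(\mathcal C(q))\le\delta/m$, so a union of at most $16/\delta$ such balls has $\nu_Y$-measure at most $16/m$. By Lemma 2.2, the set $B^{(t)}$ doubled in round $t$ therefore satisfies
$$w_t(B^{(t)})\le 32/m,\qquad \nu_Y(B^{(t)})>128/m .$$
Suppose $R$ corrections have been made, and let $R(y)$ count those with $y\in B^{(t)}$. Comparing the unnormalized weight of $y$ with the total weight gives the regret bound
$$2^{R(y)}\le 2^d\prod_{t\le R}\big(1+w_t(B^{(t)})\big)\le2^{d+64R/m}.$$
Take logarithms and average over $y\sim\nu_Y$. This gives $128R/m\le d+64R/m$, so $R\le dm/64$.

The label determines $Q'$, and hence determines $w_1,w_2,\dots$ and the final cover. Thus the query rule is legal. A label and a child number together take $O(d^2(m/\delta)\log(dS))$ bits.

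Each child receives at most a $128/m$ fraction of its parent's points, so the depth is at most $k$. A node has at most $51dS$ children, and a query visits at most $771dT$ of them. The three bounds follow.

For correctness, suppose that $q$ visits a node whose multiset contains a point $y$ near $q$. If the node was created in step 1, it lists $y$. If $q\notin Q'$, then $H$ contains a close point. Otherwise $(q,y)\in\mathcal N'$ lies in some $A_j\times B_j$, so $q$ visits a child whose multiset contains $y$. Since the tree is finite, the query succeeds. $\square$

## 3 The data structure of Andoni, Naor, Nikolov, Razenshteyn and Waingarten

The cutting modulus $\Xi(X,\epsilon)$ of [5] is the least $R$ with the following property. Every weighted graph on $X$ with edges of length at most $r$ has either a ball of radius $Rr$ holding half of the weight, or a cut of conductance at most $\epsilon$. Their cell-probe structure has approximation $O(\Xi(X,\epsilon))$ and exponents $(O(\epsilon),1+O(\epsilon))$. Algorithm 1 differs from it in three ways.

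First, a rectangle may have sides of very different measure, and may keep only a small fraction of the near pairs that touch it. This freedom is needed for a converse. The space $\ell_\infty^k$ contains a $k$-vertex expander isometrically, so its cutting modulus is $\Omega(\log k)$ for small $\epsilon$. Yet it admits approximation $O(\log\log k)$ [19].

Second, their structure handles a dense ball through the triangle inequality, which costs a constant factor in the approximation. Our set $H$ handles every query with a dense ball at no such cost.

Third, their spectral bounds pass through Cheeger's inequality, which loses a square root at each cut. In Section 5 we accumulate many small reweightings and round only once.

## 4 A matching lower bound

We now show that any search tree for a planted instance yields a rectangle as in (1). The only loss is a factor proportional to the record length. The proof follows the path on which the query finds the planted point, and stops at the first label that noticeably raises the probability of that point.

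**Theorem 4.1.** *Let $\pi$ be $\frac1{80n}$-dispersed. Suppose a randomized search tree of record length $b\ge1$ solves its $n$-point planted instance with size $S$ and time $T$. Then some rectangle satisfies*
$$\nu(B)\le\frac1n,\qquad\pi(A\times B)\ge\frac1{64b}\Big(\frac{\mu(A)}T+\frac1S\Big).$$

*Proof.* Fix the coins of the search tree. Let $P_0$, $S_0$ and $T_0$ be the resulting success probability, expected size and expected time.

A *pointer* is a record with its last label removed, so the root has the empty pointer. We write $s\lambda$ for the record with pointer $s$ and last label $\lambda$. For a record or pointer $u$, let $D_u$ be the set of datasets whose tree has a node with that record or pointer. Put $p_u=\nu^n(D_u)$, and ignore every $u$ with $p_u=0$.

The set $D_s$ is the disjoint union of the sets $D_{s\lambda}$. Since a label determines the number of children, $D_s=D_u$ whenever $s$ points to a child of a node with record $u$. The set $A_s$ of queries that visit a node with pointer $s$ depends only on $s$. Hence
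$$\sum_s p_s=S_0,\qquad\sum_sp_s\,\mu(A_s)=T_0. \tag{2}$$

*Exposed points.* Let $\nu_u$ be the law of $Y_I$ given $Y\in D_u$. The points *exposed* by $u$ form the set
$$E_u=\{y:\nu_u(y)>4\nu(y)\}.$$
Let $Z$ count the indices $i$ with $Y_i\in E_u$. By Jensen's inequality,
$$e^{n\nu_u(E_u)}\le\mathbb E[e^Z\mid D_u]\le e^{(e-1)n\nu(E_u)}/p_u .$$
Since $(e-1)\nu(E_u)\le\nu_u(E_u)/2$, it follows that $\nu_u(E_u)\le\frac2n\ln(1/p_u)$. Call a record *typical* if $p_u\ge2^{-b-5}$. Every typical record satisfies
$$\nu_u(E_u)\le 10b/n. \tag{3}$$

*Exceptional events.* There are fewer than $2^{b+1}$ records, so the tree contains an atypical one with probability at most $1/16$.

Put $\delta=\frac1{80n}$, and call $y$ *light* if $\nu(y)<\frac1{4n}$. Draw $(q,y)\sim\pi$ and an independent $y'\sim\nu$. If $y'=y$ then $(q,y')$ is close, so $\sum_y\nu(y)^2\le\delta$. By Markov's inequality, $Y_I$ fails to be light with probability at most $4n\delta$. Also, some $Y_i$ with $i\ne I$ is close to the query with probability at most $n\delta$. The three exceptional events have total probability at most $1/8$.

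*The first exposure.* Suppose that the query succeeds and no exceptional event occurs. Then it visits a node, with record $u$ say, that lists $y=Y_I$. Every dataset in $D_u$ contains $y$, so $\nu_u(y)\ge1/n>4\nu(y)$. The empty pointer exposes nothing. The first node on this path whose record $s\lambda$ exposes $y$ therefore has $y\in E_{s\lambda}\setminus E_s$.

For light $y$ define
$$\kappa_s(y)=\sum_{\lambda:\ s\lambda\text{ typical}}\frac{p_{s\lambda}}{p_s}\,\nu_{s\lambda}(y)\,\mathbf 1[y\in E_{s\lambda}\setminus E_s],$$
and set $\kappa_s(y)=0$ for all other $y$. Given $Y_I=y$, the query has law $\pi(\cdot\mid y)$ and is independent of the dataset. A union bound gives
$$P_0-\frac18\le\sum_sp_s\sum_y\kappa_s(y)\,\pi(A_s\mid y). \tag{4}$$

*Extracting a rectangle.* We have $\kappa_s(y)\le\nu_s(y)\mathbf 1[y\notin E_s]\le4\nu(y)$. By (3), the total mass of $\kappa_s$ is at most $10b/n$.

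Sort the light points by decreasing $\pi(A_s\mid y)$, and cut the list greedily into blocks of $\nu$-measure at most $1/n$. Every block except the last has measure greater than $\frac3{4n}$. So the first $4b$ blocks either exhaust the list or have measure at least $3b/n$, which exceeds the mass of $\kappa_s/4$. Since $\kappa_s/4\le\nu$, we obtain
$$\sum_y\kappa_s(y)\,\pi(A_s\mid y)\le16b\max_{B:\ \nu(B)\le1/n}\pi(A_s\times B).$$

If no rectangle satisfied the conclusion, then (2) and (4) would give
$$P_0\le\frac18+\frac14\Big(\frac{T_0}T+\frac{S_0}S\Big).$$
Averaging over the coins bounds the success probability by $5/8<2/3$, a contradiction. $\square$

Combining Theorems 2.3 and 4.1 gives the characterization.

**Theorem 4.2.** *For every class of near neighbor problems, every $\tau\ge0$ and every $\sigma\ge1$, the following are equivalent.*

1. *The pair $(\tau,\sigma)$ is achievable.*
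2. *For every $\epsilon>0$ there is a $K$ such that, for every problem in the class and every $n\ge d^K$, each $n$-point planted instance is solved by some randomized search tree with time $n^{\tau+\epsilon}$, size $n^{\sigma+\epsilon}$ and record length at most $n^\epsilon$. The search tree may depend on $\pi$.*
3. *For every $\epsilon>0$ there is a $K$ such that every problem in the class is $(m^{-K},m,m^{\tau+\epsilon},m^{\sigma+\epsilon})$-non-expanding for every integer $m\ge d^K$.*

*Proof.* The first statement implies the second by definition.

Assume the second, and apply it with $\epsilon/3$ and $n=m$. Enlarge $K$ so that $m^{-K}\le\frac1{80m}$ and $m^{\epsilon/3}\ge64$ for all $m\ge2^K$. Theorem 4.1 then gives the third statement.

Assume the third, and let $\epsilon<1/2$. Enlarge $K$ so that $m=\lceil d^K\rceil$ satisfies $m^\epsilon\ge771d$ for all $d\ge2$. In Theorem 2.3 we then have $k\le1+\frac{\log n}{(1-\epsilon)\log m}$. The time and size are at most
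$$2m^{\tau+1}n^{(\tau+2\epsilon)/(1-\epsilon)}\qquad\text{and}\qquad 2m^{\sigma+1}n^{(\sigma+2\epsilon)/(1-\epsilon)},$$
and the record length is $m^{K+O(1)}\log n$. For a large enough constant $K'$ and all $n\ge d^{K'}$, both prefactors and the record length are at most $n^\epsilon$. Since $\epsilon$ is arbitrary, $(\tau,\sigma)$ is achievable. $\square$

## 5 Applications

**Maximal Correlation.** The *maximal correlation* of $\pi$ is the largest correlation between a real function of $q$ and a real function of $y$, for $(q,y)\sim\pi$. It is zero if either marginal is a point mass.

**Theorem 5.1.** *Let $\theta,\rho\in(0,1]$. Suppose that, throughout a class of problems, every $\theta$-dispersed distribution on near pairs has maximal correlation at least $\rho$. Then $(1-\rho^2,\,1)$ and $(0,\,1/\rho^2)$ are achievable.*

The proof is in Appendix B. With $\rho=1-1/c^2$, these two pairs are the endpoints of the Euclidean trade-off in [4].

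**Average Distortion.** A metric space has *quadratic average distortion $D$* into Hilbert space if, for every finitely supported distribution $\lambda$, there is a $D$-Lipschitz map $f$ into Hilbert space with
$$\mathbb E\|f(x)-f(x')\|^2\ge\mathbb E\,\mathrm{dist}(x,x')^2,$$
where $x,x'\sim\lambda$ are independent.

**Corollary 5.2.** *Consider $c$-approximate search in the finite subsets of such a space, with $c>D+1$. Both $(1-\rho^2,1)$ and $(0,1/\rho^2)$ are achievable for $\rho=1-D^2/(c-1)^2$.*

*Proof.* Scale so that $r=1$. Let $\pi$ be $\theta$-dispersed with maximal correlation $\rho'$, and take the map $f$ for $\lambda=(\mu+\nu)/2$. Let $V_1$ and $V_2$ be the variances of $f$ under $\mu$ and $\nu$, and let $\Delta$ be the distance between its two means.

For independent $(q,y),(q',y')\sim\pi$, we have $\mathrm{dist}(q,y')>c$ with probability at least $1-\theta$. On that event, $\mathrm{dist}(q,q')$ and $\mathrm{dist}(y,y')$ both exceed $c-1$. Hence
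$$V_1+V_2+\Delta^2/2=\mathbb E\|f(x)-f(x')\|^2\ge(1-\theta)(c-1)^2 .$$
Applying the definition of $\rho'$ to each coordinate of $f$ gives
$$D^2\ge\mathbb E\|f(q)-f(y)\|^2\ge(1-\rho')(V_1+V_2)+\Delta^2\ge(1-\rho')(1-\theta)(c-1)^2 .$$
Now apply Theorem 5.1 and let $\theta\to0$. This is allowed because the set of achievable pairs is closed. $\square$

**The Spaces $\ell_p$.** For $2\le p<\infty$, the space $\ell_p$ has quadratic average distortion $O(p)$ into Hilbert space [23, 24, 22]. A finite subset of $\ell_p$ may be, for example, the set of all vectors of a given dimension and bit precision.

**Corollary 5.3.** *Consider $c$-approximate search in the finite subsets of $\ell_p$, where $2\le p<\infty$. If $c$ exceeds a large constant times $p$, then $(O(p^2/c^2),\,1)$ and $(0,\,1+O(p^2/c^2))$ are achievable. For all $c\ge1$, every achievable pair satisfies $\tau+\sigma-1\ge\frac1{16c^2}$.*

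*Proof.* The upper bounds follow from Corollary 5.2.

For the lower bound we use the standard noisy cube, as in [26, 4]. By Dvoretzky's theorem, $\{\pm1\}^d$ embeds in $\ell_p$ so that points at Hamming distance $h$ are at distance between $\sqrt h$ and $2\sqrt h$. Let $\alpha=\frac1{32c^2}$ and $r=2\sqrt{2\alpha d}$. Pairs with $h\le2\alpha d$ are near, and close pairs have $h\le d/4$.

Draw $q$ uniformly and obtain $y$ by flipping each bit with probability $\alpha$. Let $\pi$ be the law of $(q,y)$ given $h\le2\alpha d$, an event of probability at least $1/2$. The marginals of $\pi$ are uniform, so $\pi$ is $e^{-d/8}$-dispersed by Hoeffding's inequality. With $\rho=1-2\alpha$, the two-function hypercontractive inequality [25, Chapter 10] gives
$$\pi(A\times B)\le2\big(\mu(A)\nu(B)\big)^{1/(1+\rho)}.$$

Take the rectangle from the third statement of Theorem 4.2, with $m=\lceil d^K\rceil$ and $d$ large. Its mass $z=\pi(A\times B)$ satisfies $z\ge m^{-\sigma-\epsilon}$ and $z^{1+\rho}\le4z\,m^{\tau+\epsilon-1}$. Letting $d\to\infty$ and then $\epsilon\to0$ yields $\tau+\rho\sigma\ge1$. Therefore $\tau+\sigma-1\ge1-\rho=\frac1{16c^2}$. $\square$

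## A Missing proof for the best response

*Proof of Lemma 2.2.* We show that at least half of any nonempty $U_0\subseteq\mathcal N'$ can be covered by at most $17S$ rectangles that satisfy item 3, with each query in at most $257T$ of them. Since $|\mathcal N'|\le2^{2d}$, repeating this at most $2d+1\le3d$ times on the uncovered pairs proves the lemma.

Let $\pi_0$ be uniform on $U_0$. Let $\pi_1$ be any distribution on $\mathcal N'$ whose marginal on $X'$ is $w$. Put $\omega=(\pi_0+\pi_1)/2$, with marginals $\omega_Q$ and $\omega_X$. It suffices to cover all but $1/4$ of the mass of $\omega$. We maintain a set $U$ of remaining pairs, initially the support of $\omega$.

*Dense balls.* While some $q\in Q'$ has $\omega(U\cap(Q\times\mathcal C(q)))>\delta/16$, remove these pairs from $U$. This happens at most $16/\delta$ times. Let $B_0$ be the union of the balls used, intersected with $X'$. The rectangle $Q'\times B_0$ covers every removed pair.

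*Peeling.* For $j=1,2,\dots$ do the following.

1. If the pairs of $U$ containing a query $q$ have positive mass less than $\omega_Q(q)/16$, discard them. Do the same for a point $y$, with threshold $\omega_X(y)/16$. Repeat until neither rule applies.
2. If $\omega(U)<1/16$, stop.
3. Otherwise $\omega(\cdot\mid U)$ is $\delta$-dispersed, because its point marginal gives mass at most $\delta$ to each ball $\mathcal C(q)$ with $q\in Q'$. Take a rectangle that satisfies (1) for this distribution, and intersect its sides with the supports of the two marginals. This preserves (1). Call the result $A_j\times B_j$, and remove its pairs from $U$.

Let $g_j$ be the mass removed in step 3 of round $j$, and let $U$ denote the set just before that removal. By (1) and step 1,
$$w(B_j)\le2\,\omega_X(B_j)\le32\,\omega(U\cap(Q\times B_j))\le\frac{32}m$$
and
$$g_j\ge\frac{\omega(U\cap(A_j\times X))}T+\frac{\omega(U)}S\ge\frac1{16}\Big(\frac{\omega_Q(A_j)}T+\frac1S\Big).$$
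Since $\sum_jg_j\le1$, at most $16S$ rectangles are peeled, and $\sum_j\omega_Q(A_j)\le16T$.

*Bounding the load.* Keep each query only in the first $\lfloor256T\rfloor$ of the sets $A_j$, $j\ge1$, that contain it. By Markov's inequality, the affected queries have $\omega_Q$-mass at most $1/16$.

Each query and each point is discarded at most once, so step 1 loses mass at most $2/16$ in total. The final set $U$ has mass less than $1/16$. Together with the affected queries, the uncovered mass is at most $1/4$. Including $Q'\times B_0$, there are at most $16S+1\le17S$ rectangles, and each query lies in at most $256T+1\le257T$ of them. $\square$

## B Analysis of the maximal correlation bound

We turn a correlation that survives reweighting into a small non-expanding set. The process below is a discrete form of Eldan's stochastic localization [16]. Each step uses the local perturbation that relates maximal correlation to the contraction of relative entropy [1, 7].

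**Lemma B.1.** *Let $0<\gamma<\rho^2\le1$. There are $\kappa\in(0,1)$ and $M_0$, depending only on $\gamma$ and $\rho$, such that the following holds for $M\ge M_0$. Let $\pi$ be a distribution on a finite set $Q\times X$. Suppose that every distribution $\pi'$ with $\pi'\le M^2\pi$ pointwise has maximal correlation at least $\rho$. Then some rectangle satisfies*
$$\mu(A)\le1/M,\qquad\nu(B)\le M^{-\gamma}/\kappa,\qquad\pi(A\times B)\ge\kappa/M .$$

*Proof.* Choose $\eta\in(0,1/2)$ so that $\gamma':=\rho^2/(1+\eta^2)\ge\gamma+8\eta$. Let $M\ge1/\eta$ and $L=\ln M$. We may assume that $\mu$ has full support.

*The process.* Start with $F_0\equiv1$ on $Q$ and $G_0\equiv1$ on $X$. Call $q$ *active* at time $t$ if $1/M<F_t(q)<M$, and let
$$Z_t=\sum_{q\text{ active}}\mu(q)F_t(q).$$
If $Z_t<\eta$, the process has *halted* and nothing changes afterwards. Otherwise the distribution
$$\pi_t(q,y)=\pi(q,y)\,F_t(q)\,\mathbf 1[q\text{ active}]/Z_t$$
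is at most $M^2\pi$. By hypothesis there is a nonzero function $\phi_t$ on the active queries, with mean zero under $\pi_t$, such that $\psi_t(y)=\mathbb E_{\pi_t}[\phi_t\mid y]$ satisfies
$$\mathbb E_{\pi_t}\psi_t^2\ge\rho^2\,\mathbb E_{\pi_t}\phi_t^2. \tag{5}$$
Scale so that $\max|\phi_t|=\eta$, and extend both functions by zero. With an independent uniform sign $\xi_t$, set
$$F_{t+1}=F_t\,(1+\xi_t\phi_t),\qquad G_{t+1}=G_t\,(1+\xi_t\psi_t).$$

Each $F_t(q)$ and $G_t(y)$ is a positive martingale. So is $G_t^q(y)$, the process $G_t(y)$ stopped when $q$ becomes inactive. Inactive queries stay inactive. Moreover, $F_t\le2M$ and $\sum_q\mu(q)F_t(q)=1$ always hold.

Each step before halting increases $\sum_qF_t(q)^2$ by at least $\eta^2/M^2$ in expectation, and this sum is bounded. Hence there is a fixed time $t^*$ by which the process has halted with probability at least $1-\eta$.

*A submartingale.* Define
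$$\Phi_t=\sum_{q,y}\pi(q,y)\,F_t(q)\big(\ln G^q_t(y)-\gamma'\ln F_t(q)\big).$$
Let $h(z)=\mathbb E_\xi[(1+\xi z)\ln(1+\xi z)]=\sum_{j\ge1}\frac{z^{2j}}{2j(2j-1)}$. For $|z|<1$ we have $z^2/2\le h(z)\le(1+z^2)z^2/2$. Under $\pi_t$, the conditional mean of $1+\xi_t\phi_t(q)$ given $y$ is $1+\xi_t\psi_t(y)$. The expected increment of $\Phi_t$ before halting is therefore
$$Z_t\big(\mathbb E_{\pi_t}h(\psi_t)-\gamma'\,\mathbb E_{\pi_t}h(\phi_t)\big).$$
This is nonnegative by (5) and the choice of $\gamma'$. Thus $\mathbb E\,\Phi_{t^*}\ge0$.

*The tilted law.* Let $\tilde{\mathbb P}$ be the law that draws the signs and then draws $(q,y)$ with probability $\pi(q,y)F_{t^*}(q)$. Put $\Lambda=\ln F_{t^*}(q)$ and $W=\ln G^q_{t^*}(y)$. The previous step says that $\tilde{\mathbb E}W\ge\gamma'\,\tilde{\mathbb E}\Lambda$.

We have $\tilde{\mathbb E}e^{-\Lambda}=1$, and the martingale property gives $\tilde{\mathbb E}e^{W-\Lambda}=1$. Since $z_+\le e^z$, both $(-\Lambda)_+$ and $(W-\Lambda)_+$ have mean at most $1$.

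If $\Lambda<L$, then the process has not halted, or it has halted with $q$ still active, or $F_{t^*}(q)\le1/M$. So $\tilde{\mathbb P}(\Lambda<L)\le\eta+\eta+1/M\le3\eta$. It follows that
$$\tilde{\mathbb E}W\ge\gamma'\big((1-3\eta)L-1\big)\ge(\gamma+5\eta)L-1 .$$

Let $\mathcal E$ be the event that $\Lambda\ge L$ and $W\ge\gamma L$. Outside $\mathcal E\cup\{\Lambda<L\}$ we have $W<\gamma L$. Everywhere we have $W\le L+1+(W-\Lambda)_+$. Hence
$$\tilde{\mathbb E}W\le\gamma L+\big(\tilde{\mathbb P}(\mathcal E)+3\eta\big)(L+1)+1 .$$
For large enough $M$, the last two displays give $\tilde{\mathbb P}(\mathcal E)\ge\eta$.

*Rounding.* Define the random sets
$$A=\{q:F_{t^*}(q)\ge M\},\qquad B=\{y:\max_{t\le t^*}G_t(y)\ge M^\gamma\}.$$
We always have $\mu(A)\le1/M$. The maximal inequality for nonnegative martingales gives $\mathbb E\,\nu(B)\le M^{-\gamma}$. On $\mathcal E$ the pair $(q,y)$ lies in $A\times B$, so $\eta\le2M\,\mathbb E\,\pi(A\times B)$. With $\kappa=\eta/4$, some outcome of the signs therefore satisfies
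$$M\pi(A\times B)\ge\kappa+\kappa M^\gamma\nu(B).$$
The left side is at most $M\mu(A)\le1$, and the two remaining bounds follow. $\square$

*Proof of Theorem 5.1.* We verify the third statement of Theorem 4.2. Fix $0<\gamma<\rho^2$. If $\pi$ is $\delta$-dispersed, then every distribution $\pi'\le M^2\pi$ is supported on near pairs and is $M^4\delta$-dispersed. So Lemma B.1 applies whenever $M\ge M_0$ and $M^4\delta\le\theta$. In both cases below, $m\le M\le m^{O(1)}$. Both conditions therefore hold for $\delta=m^{-K}$ and $m\ge d^K$, once $K$ is large.

For the pair $(0,1/\rho^2)$, take $M=(m/\kappa)^{1/\gamma}$. The rectangle of the lemma has $\nu(B)\le1/m$ and
$$\pi(A\times B)\ge\frac\kappa M\ge\frac\kappa2\Big(\mu(A)+(\kappa/m)^{1/\gamma}\Big).$$

For the pair $(1-\rho^2,1)$, take $M=m$ and exchange the roles of $Q$ and $X$ in the lemma. Now $\nu(B)\le1/m$ and $\mu(A)\le m^{-\gamma}/\kappa$, so
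$$\pi(A\times B)\ge\frac\kappa m\ge\frac{\kappa^2}2\Big(\frac{\mu(A)}{m^{1-\gamma}}+\frac1m\Big).$$

Given $\epsilon$, choose $\gamma$ so that $1/\gamma\le1/\rho^2+\epsilon/2$ and $1-\gamma\le1-\rho^2+\epsilon/2$. Then take $K$ large enough that $m^{\epsilon/2}$ absorbs the constants. $\square$
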